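\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}{\sc Lemma}[section]
\newtheorem{proposition}{\sc Proposition}[section]
\newtheorem{corollary}{\sc Corollary}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Proof}{\noindent\textsc{Proof:} }
\newcommand{\Fin}{\hfill$\blacksquare$\medskip}

\title{\textbf{Exact controllability of energy-critical and supercritical wave equations through a primal method and high-frequency waves}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
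We study the exact controllability of large solutions to wave equations and systems with a polynomial nonlinearity of odd degree. The degree, the sign and the dimension $d\ge2$ are arbitrary. The control region and the control time are those given by the multiplier method in the linear case. We prove that two smooth states can be joined whenever their free evolutions stay smooth in two cones. For a ball controlled from its boundary this condition is also necessary, so blow-up in the domain of determinacy is the only obstruction. We also prove that the three-dimensional defocusing quintic equation is exactly controllable in the whole energy space, in the same time for all data. The linearized problem is solved by a space-time variational method, which produces smooth controls with polynomial bounds even when the potential oscillates rapidly. This lets us use large high-frequency waves, sent from the control region, to cancel source terms far from that region.
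\end{abstract}

\noindent\textbf{Mathematics Subject Classification (2020)-} 93B05, 35L71, 93C20.

\section{Introduction. The exact controllability problem}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded domain with smooth boundary and outer normal $\nu$. Given an open set $\omega\subset\Omega$ and $T>0$, we consider
\begin{equation}\label{state}
\left\{\begin{array}{ll}
\Box y+f(y)=v1_\omega & \text{in } Q:=\Omega\times(0,T),\\
y=0 & \text{on } \Sigma:=\partial\Omega\times(0,T),\\
(y,y_t)(\cdot,0)=(y_0,y_1) & \text{in } \Omega.
\end{array}\right.
\end{equation}
Here $\Box=\partial_t^2-\Delta$, and the state $y$ and the control $v$ take values in $\R^m$. We write $\omega_T=\omega\times(0,T)$. Throughout, we assume that
\begin{equation}\label{hypf}
\begin{array}{c}
f:\R^m\to\R^m \text{ is a polynomial map of odd degree } r\ge3,\\
\text{and the values of its homogeneous part $F$ of degree $r$ span } \R^m.
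\end{array}
\end{equation}
This covers every scalar polynomial of odd degree $r\geq 3$, and $f(y)=\pm|y|^{r-1}y$ for real, complex or vector fields. The energy-critical case is $(d-2)r=d+2$, and larger degrees are supercritical.

We fix $x_0\in\R^d\setminus\partial\Omega$ and set
\[
\Gamma_0=\{x\in\partial\Omega:(x-x_0)\cdot\nu\ge0\},\qquad R=\max_{\overline\Omega}|x-x_0|.
\]
Our geometric assumption is the usual multiplier condition:
\begin{equation}\label{geo}
\omega\supset\Omega\cap O\ \text{ for some open set } O\supset\Gamma_0,\qquad T>2R.
\end{equation}
Given $(y_0,y_1)$ and a target $(z_0,z_1)$, the exact controllability problem asks for a control such that $(y,y_t)(\cdot,T)=(z_0,z_1)$. For $f=0$ it is solvable under \eqref{geo}, see \cite{Lions}, and more generally under the geometric control condition \cite{BLR}.

For nonlinear equations, fixed-point methods keep the linear time but need almost linear growth. Zuazua \cite{Z93} reached $|y|\log^2|y|$ in one dimension and showed that faster growth can destroy controllability through blow-up. In higher dimensions, the logarithmic exponents $1/2$ and $3/2$ appear in \cite{FYZ} and \cite{DZZ,CLM}.

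For defocusing subcritical powers, Dehman, Lebeau and Zuazua \cite{DLZ} combined stabilization with local controllability; see also \cite{JL}. The time then depends on the data. Dehman and Lebeau \cite{DL} obtained the linear time for data with small low frequencies. Coron and Tr\'elat \cite{CT} connected steady states in one dimension in large time. Whether a power nonlinearity allows one control time for all data is a long-standing question \cite{DLZ,ZZ}.

Much less is known at and above the critical exponent, where the compactness behind these results is lost. For the quintic equation on three-dimensional compact manifolds, Laurent \cite{Lau} treated bounded data that are small in a weaker norm. For supercritical powers we know of no general large-data controllability theorem, in any time. Some condition on the data is then needed, since even defocusing complex-valued solutions can blow up \cite{SWZ}.

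Our purpose is to treat these two regimes. For $R<\varrho<T/2$, define the cones
\[
C_-^\varrho=\{(x,t)\in\overline Q:t+|x-x_0|\le\varrho\},\qquad
C_+^\varrho=\{(x,t)\in\overline Q:T-t+|x-x_0|\le\varrho\}.
\]
A function on a closed set is called smooth if it has a $C^\infty$ extension.

\begin{theorem}\label{th:main}
Assume \eqref{hypf} and \eqref{geo}, and let $R<\varrho<T/2$. Let $y^\pm$ be smooth on $C_\pm^\varrho$, vanish on $\Sigma$, and satisfy $\Box y^\pm+f(y^\pm)=0$ in $C_\pm^\varrho\cap(Q\setminus\omega_T)$. Then there is $y\in C^\infty(\overline Q)$, vanishing on $\Sigma$, such that
\[
\Box y+f(y)=0\ \text{ in } Q\setminus\omega_T,\qquad y=y^-\ \text{ near } t=0,\qquad y=y^+\ \text{ near } t=T.
\]
\end{theorem}

The control is $v=\Box y+f(y)$. No smallness is assumed. For instance, any two smooth steady states can be joined in any time $T>2R$. For a ball controlled from its boundary, we obtain a necessary and sufficient condition (Corollary~\ref{cor:ball}). In the critical defocusing case, all finite-energy data are allowed:

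\begin{theorem}\label{th:crit}
Let $d=3$, $m=1$ and $f(y)=y^5$, and assume \eqref{geo}. For all $(y_0,y_1)$ and $(z_0,z_1)$ in $H_0^1(\Omega)\times L^2(\Omega)$, there is $v\in L^2(\omega_T)$ such that \eqref{state} has a solution
\[
y\in C([0,T];H^1_0(\Omega))\cap C^1([0,T];L^2(\Omega))\cap L^5(0,T;L^{10}(\Omega))
\]
with $(y,y_t)(\cdot,T)=(z_0,z_1)$.
\end{theorem}

Our starting point is the primal method of C\^{\i}ndea, Fern\'andez-Cara and M\"unch \cite{CFM}, which goes back to Fursikov and Imanuvilov \cite{FI} and was applied to almost linear equations in \cite{CLM}. One minimizes a cost involving both the state and the control. The optimal pair is then given by a space-time variational problem, which a Carleman estimate makes coercive. The coercivity constant depends only on the $L^\infty$ norm of the potential. We can therefore linearize around waves of arbitrarily high frequency.

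We send such waves along rays that start and end in the control region. Their profiles are tall and narrow, so that their only effect on average is a source term along the rays. This source acts as a new control, and the construction can be repeated.

Several ingredients are borrowed. Using a large auxiliary trajectory is Coron's return method \cite{Coron}. Enlarging the space of controls by means of the nonlinearity, and the role of odd degree, come from Jurdjevic and Kupka \cite{JK} and Agrachev and Sarychev \cite{AS}; see \cite{BDP} for recent developments. The expansions are those of weakly nonlinear geometric optics \cite{Rauch}, and the concentrated profiles resemble the intermittent ones of \cite{BV}. Obtaining smooth controls by differentiation in time follows \cite{DL,EZ}.

Section~\ref{sec:lin} solves the linearized problem. Section~\ref{sec:nl} proves Theorem~\ref{th:main}. Section~\ref{sec:app} treats the ball and the critical equation, and Section~\ref{sec:com} contains comments. The observability inequality is proved in the Appendix.

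\section{A variational approach to the linearized problem}\label{sec:lin}

We fix $\varrho\in(R,T/2)$, and then $\varrho_0$, $\beta\in(0,1)$ and $\tau>0$ such that
\[
R/\sqrt\beta+2\tau<\varrho_0<\varrho .
\]
For $t_0\in[\varrho_0,T-\varrho_0]$, let
\begin{equation}\label{psi}
\psi(x,t)=|x-x_0|^2-\beta(t-t_0)^2 .
\end{equation}
If $x\in\overline\Omega$ and $\psi(x,t)\ge0$, then $2\tau<t<T-2\tau$.

Set $I=[\tau,T-\tau]$ and $J=(-1,T+1)$. Choose an open set $O'$ with $\Gamma_0\subset O'\Subset O$. Let $\kappa$ be a smooth function, supported in $O\times I$ and equal to $1$ on $O'\times[\frac32\tau,T-\frac32\tau]$. We write
\[
G\equiv G'\quad\text{if $G-G'$ belongs to $L^2(Q)$ and vanishes outside $\omega_T$.}
\]
We denote by $\cD$ the space of smooth functions $\overline Q\to\R^m$ supported in $\overline\Omega\times I$, and by $\cW$ the subspace of those that vanish on $\Sigma$.

By a \emph{weak solution} we mean a function $q$ such that $q$ and $\Box q$ are locally $L^2$ in time with values in $L^2(\Omega)$, the Dirichlet condition being understood by transposition. Then $(q,q_t)$ is continuous in $L^2\times H^{-1}$, with norm on $J$ bounded by the $L^2(\Omega\times J)$ norms of $q$ and $\Box q$. We say that $q$ has \emph{finite energy} if $(q,q_t)$ is continuous in $H_0^1\times L^2$.

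We use the following Carleman estimate.

\begin{theorem}[{\cite[Theorem 2.1]{BBE}}]\label{th:carl}
Assume that $x_0\notin\overline\Omega$. There are $\lambda,C_0,C,s_0>0$ such that, with $\varphi=e^{\lambda(\psi+C_0)}$ and $s\ge s_0$,
\[
s^3\iint_{\Omega\times J}e^{2s\varphi}|u|^2\le C\iint_{\Omega\times J}e^{2s\varphi}|\Box u|^2+Cs\iint_{\Gamma_0\times J}e^{2s\varphi}|\partial_\nu u|^2
\]
for every finite-energy $u$ with $\Box u\in L^2$ and compact time support in $J$.
\end{theorem}

For a matrix potential $V(x,t)$, set $L=\Box+V$ and $L^*=\Box+V^{\mathsf T}$. In this section, $\|\cdot\|$ is the norm of $L^2(\Omega\times J)$. The next lemma is of a classical type. Its proof in the Appendix also covers $x_0\in\Omega$.

\begin{lemma}\label{lem:obs}
For every $M>0$ there is $C$ such that, if $\|V\|_{L^\infty}\le M$, every weak solution $q$ satisfies
\begin{equation}\label{obs}
\|q\|\le C\bigl(\|L^*q\|+\|\kappa q\|\bigr).
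\end{equation}
\end{lemma}

Given a source $H$, we minimize $\|z\|^2+\|u\|^2$ among the pairs supported in $\overline\Omega\times I$ such that $Lz=H+\kappa u$. As in \cite{CFM}, the optimal pair has the form $z=L^*p$, $u=-\kappa p$, where $p$ solves a fourth-order problem. We now solve that problem and estimate all the derivatives of its solution.

\begin{proposition}\label{prop:lin}
Let $V$ be smooth on $\overline Q$. There is a linear map $H\mapsto(z,p)$, defined for $H\in L^2(Q)$ supported in $\overline\Omega\times I$, such that $z$ has finite energy, is supported in $\overline\Omega\times I$, and satisfies
\[
\Box z+Vz=H-\kappa^2p\equiv H.
\]
If $j\ge0$, $\|V\|_{L^\infty}\le M$ and $1+\|V\|_{C^j}\le K$, then
\begin{equation}\label{tame}
\|z\|_{H^{j+1}(Q)}+\|p\|_{H^j(Q)}\le C(j,M)\,K^{A_j}\,\|H\|_{H^j(Q)},
\end{equation}
where $A_j$ depends only on $j$. We write $z=\Lambda_VH$. In particular, $\Lambda_V$ maps $\cD$ into $\cW$.
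\end{proposition}

\Proof We multiply $V$ by a fixed cutoff in time, equal to $1$ on $I$ and supported in $(0,T)$, and extend it by zero. This does not change $Vz$.

\emph{Existence.} Let $P$ be the space of weak solutions $q$ on $\Omega\times\R$ such that $L^*q$ is supported in $\overline\Omega\times I$. An element of $P$ is determined by $L^*q$ and by its Cauchy data at $t=T-\tau$, and both can be chosen freely. By \eqref{obs}, $P$ is a Hilbert space for the left side of
\begin{equation}\label{var}
\iint L^*p\cdot L^*q+\iint\kappa^2p\cdot q=\iint H\cdot q\qquad\forall q\in P,
\end{equation}
and the right side is continuous. Let $p\in P$ be the solution of \eqref{var}, and set $z=L^*p$.

Let $\tilde z$ solve $L\tilde z=H-\kappa^2p$ with zero data at $t=\tau$. Green's formula and \eqref{var} give
\[
\iint_{\Omega\times I}(z-\tilde z)\cdot L^*q=\bigl[(\tilde z_t,q)_{L^2}-\langle q_t,\tilde z\rangle\bigr]_{t=T-\tau}\qquad\forall q\in P.
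\]
Hence $\tilde z$ has zero data at $t=T-\tau$, and $z=\tilde z$.

\emph{Time derivatives.} Suppose that $Z$ has finite energy and compact time support in $J$, that $q$ is a weak solution, and that
\[
LZ+\kappa^2q=H_1,\qquad L^*q-Z=H_2 .
\]
Green's formula gives $\|Z\|^2+\|\kappa q\|^2=\iint(H_1\cdot q-H_2\cdot Z)$. With \eqref{obs}, this yields
\begin{equation}\label{apriori}
\|Z\|+\|q\|\le C(M)\bigl(\|H_1\|+\|H_2\|\bigr).
\end{equation}
The pair $(z,p)$ solves this system with $(H_1,H_2)=(H,0)$. Its $j$-th time derivative solves it with
\[
H_1=\partial_t^jH-[\partial_t^j,V]z-[\partial_t^j,\kappa^2]p,\qquad H_2=-[\partial_t^j,V^{\mathsf T}]p .
\]
These terms are supported in $0\le t\le T$ and contain only lower time derivatives of $z$ and $p$. We argue by induction, replacing the last derivative by a difference quotient. Then \eqref{apriori} bounds $\|\partial_t^jz\|+\|\partial_t^jp\|$ by the right side of \eqref{tame}.

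\emph{Space derivatives.} If $u$ is a weak solution and $\Box u\in H^j(\Omega\times\R)$ is supported in $0\le t\le T$, then
\begin{equation}\label{reg}
\|u\|_{H^{j+1}(\Omega\times J)}\le C\bigl(\|\Box u\|_{H^j}+\|\partial_t^{j+1}u\|_{L^2(\Omega\times(-1,0))}\bigr).
\end{equation}
Indeed, $u$ is the sum of a free wave and a solution that vanishes for $t\le0$. The first is estimated by an eigenfunction expansion, and the second by standard hyperbolic regularity.

For $j=0$, \eqref{tame} follows from \eqref{apriori} and \eqref{reg}. Suppose it holds for $j-1$. Applying \eqref{reg} to $\Box p=z-V^{\mathsf T}p$ bounds $p$ in $H^j$. Applying it to $\Box z=H-Vz-\kappa^2p$ then bounds $z$ in $H^{j+1}$. \Fin

From now on we fix an integer $j_0>(d+1)/2$, so that $H^{j_0}(Q)$ is an algebra.

\begin{lemma}\label{lem:inv}
There is an exponent $A$, and for each $M$ a constant $c(M)>0$, with the following property. Let $g(x,t,z)$ be a polynomial in $z$ of degree at most $r$, with $g(x,t,0)=0$. Assume that its coefficients are smooth, bounded by $M$ in $L^\infty$ and by $K\ge1$ in $C^{j_0}$. If $E\in\cD$ and $\|E\|_{H^{j_0}}\le c(M)K^{-A}$, then there is $z\in\cW$ such that $\Box z+g(x,t,z)\equiv E$.
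\end{lemma}

\Proof Write $g=Vz+g_2(z)$, where $g_2$ vanishes to second order at $z=0$. On the ball of radius $\delta\le1$ in $H^{j_0}$, the map $g_2$ has Lipschitz constant at most $CK\delta$. Take $\delta$ to be a small multiple of $K^{-A_{j_0}-1}$ and $A=2A_{j_0}+1$. By \eqref{tame}, the map $z\mapsto\Lambda_V(E-g_2(z))$ is a contraction on the functions of this ball that are supported in $\overline\Omega\times I$. Its fixed point is smooth, because $\Lambda_V$ gains one derivative and $g_2$ preserves $H^j$ for $j\ge j_0$. \Fin

\section{Analysis of the nonlinear problem}\label{sec:nl}

\subsection{Attainable and removable sources}

Choose smooth cutoffs $\chi_\pm$, supported in the relative interior of $C_\pm^\varrho$ and equal to $1$ near $C_\pm^{\varrho_0}$. Set
\begin{equation}\label{ybar}
\bar y=\chi_-y^-+\chi_+y^+,\qquad D=\overline Q\setminus(C_-^{\varrho_0}\cup C_+^{\varrho_0}).
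\end{equation}
Note that $D\subset\overline\Omega\times(2\tau,T-2\tau)$. Near $C_\pm^{\varrho_0}$, the function $\bar y$ solves the equation outside $\omega_T$. After a further cutoff, we therefore have
\[
\Box\bar y+f(\bar y)\equiv H_0,\qquad H_0\in\cD,\qquad \operatorname{supp}H_0\subset D.
\]
Define
\[
\begin{aligned}
\cN(w)&=\Box w+f(\bar y+w)-f(\bar y),\\
\cS&=\{H\in\cD:\ \cN(w)\equiv H\text{ for some }w\in\cW\},\\
\cG&=\{G\in\cD:\ H+\lambda G\in\cS\text{ for all }H\in\cS\text{ and }\lambda\in\R\}.
\end{aligned}
\]
We call the elements of $\cS$ \emph{attainable} and those of $\cG$ \emph{removable}. Theorem~\ref{th:main} will follow, with $y=\bar y+w$, once we know that $-H_0\in\cS$.

\begin{lemma}\label{lem:G}
The set $\cG$ is a linear subspace of $\cD$, closed for the $H^{j_0}$ norm. It contains every $G\in\cD$ with $G\equiv0$.
\end{lemma}

\Proof Only closedness needs a proof. By Lemma~\ref{lem:inv}, applied to $g=f(\bar y+w+z)-f(\bar y+w)$, the set $\cS$ is open in $\cD$ for this norm. Let $G_n\in\cG$ converge to $G\in\cD$, and let $H\in\cS$. For large $n$ we have $H+\lambda(G-G_n)\in\cS$. Adding $\lambda G_n$ gives $H+\lambda G\in\cS$. \Fin

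Let $\cO$ be the set of points of $\overline\Omega\times(\tau,T-\tau)$ that have a relative neighbourhood $N$ with $C_c^\infty(N\cap Q)\subset\cG$. This set is relatively open and contains $(\overline\Omega\cap O)\times(\tau,T-\tau)$. A partition of unity shows that $C_c^\infty(\cO\cap Q)\subset\cG$. Our aim is to prove that $D\subset\cO$.

\subsection{The beams}

We use two kinds of families of light rays $\gamma(s,\zeta)$, with $|s|<\ell$ and $\zeta\in U$. Both lie in $\overline\Omega\times(\tau,T-\tau)$. Let $\xi$ be a unit vector.

A \emph{straight beam} is given by $\gamma(s,\zeta)=(\zeta+s\xi,t_*+s)$, where $U\subset\R^d$ is open. Its image $B_1$ must lie in $Q$. We set $\phi_1=t-\xi\cdot x$ and $B_2=\emptyset$.

For a \emph{reflected beam}, $U$ is a small coordinate neighbourhood in $\Sigma$ of a point $(x_*,t_*)$ with $\xi\cdot\nu(x_*)>0$. For $\zeta=(x',t')$, let $\xi'=\xi-2(\xi\cdot\nu(x'))\nu(x')$ and
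\[
\gamma(s,\zeta)=(x'+s\xi,t'+s)\ \text{ if } s\le0,\qquad
\gamma(s,\zeta)=(x'+s\xi',t'+s)\ \text{ if } s\ge0.
\]
For small $\ell$ and $U$, these two maps are diffeomorphisms onto relatively open subsets $B_1$ and $B_2$ of $\overline Q$. We call these sets the \emph{legs}. They meet $\Sigma$ exactly in $U$. On each leg, define $\phi_l(\gamma(s,\zeta))=t'-\xi\cdot x'$. The vectors $\xi$ and $\xi'$ have the same tangential part and $|\xi'|=1$, so
\[
d\phi_1=dt-\xi\cdot dx,\qquad d\phi_2=dt-\xi'\cdot dx .
\]
Both phases solve the eikonal equation, and they agree on $U$. After shrinking the beam, $\nabla\phi_1\ne\nabla\phi_2$ on $B_1\cap B_2$.

In both cases, $\phi_l\circ\gamma$ is a function of $\zeta$ only, which we denote by $\phi$. We say that the beam is \emph{anchored} if
\[
\gamma(s,\zeta)\in\cO\cap Q\quad\text{whenever } \ell/2\le|s|<\ell .
\]
We fix $\chi\in C_c^\infty(-\ell,\ell)$ equal to $1$ on $[-\ell/2,\ell/2]$.

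Let $h(s,\zeta)$ be compactly supported and smooth on each leg. It defines functions $h_1$ on $B_1$ and $h_2$ on $B_2$, which we extend by zero. We put
\[
[h]=h_1-h_2 .
\]
If $h$ is continuous at $s=0$, then $[h]$ vanishes on $\Sigma$. An \emph{amplitude} is a real function $h$ of this continuous kind. For an anchored beam, $[h]e\in\cG$ for every $e\in\R^m$ whenever $h$ is supported in $|s|\ge\ell/2$.

The transport operator on the leg $B_l$ is $\cT=2\partial_s+\Box\phi_l$. It appears in the identity
\begin{equation}\label{wkb}
\Box\bigl(h_l\,\Phi(k\phi_l)\bigr)=k\,\Phi'(k\phi_l)\,(\cT h)_l+\Phi(k\phi_l)\,\Box h_l .
\end{equation}
We denote by $a>0$ the solution of $\cT a=0$ with $a=1$ at $s=0$.

\subsection{High-frequency waves and their mean effect}

Fix an anchored beam, and let $k\ge1$ be a large parameter. An \emph{oscillating sum of order $N$} is a real-valued finite sum
\[
k^{-N}\sum_{n\in\mathbb{Z}^2}E_n(x,t)\,e^{\ii k(n_1\phi_1+n_2\phi_2)} .
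\]
The coefficients are smooth, supported in $\overline\Omega\times I$ and independent of $k$. We require $E_n$ to have compact support in $B_l$ whenever $n_l\ne0$, and we call $E_0$ the \emph{mean}. Products of such sums are again of this form, and the orders add. The symbol $\mathrm{Osc}_N$ stands for a finite sum of oscillating sums of orders at least $N$. Thus $\|\mathrm{Osc}_N\|_{C^j}\le Ck^{j-N}$.

\begin{lemma}\label{lem:corr}
Let $E$ be an oscillating sum of order $N\ge0$ with zero mean. There is $u=\mathrm{Osc}_{N+1}$ in $\cW$ such that
\[
\Box u+E=G_k+\mathrm{Osc}_{N+1},\qquad G_k\in\cG .
\]
\end{lemma}

\Proof We treat each term of $E$ separately and take real parts at the end.

Suppose that $n_1n_2\ne0$. For $\Psi=n_1\phi_1+n_2\phi_2$, the quantity
\[
b=\Psi_t^2-|\nabla\Psi|^2=2n_1n_2(1-\nabla\phi_1\cdot\nabla\phi_2)
\]
does not vanish on $B_1\cap B_2$. Take
\[
u=k^{-N-2}\,b^{-1}E_n\bigl(e^{\ii k\Psi}-e^{\ii k(n_1+n_2)\phi_2}\bigr).
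\]
This function vanishes on $\Sigma$. Its first part cancels the given term up to order $N+1$. By \eqref{wkb}, its second part contributes only terms of order at least $N+1$.

Suppose now that $n_l$ is the only nonzero component of $n$. On the leg $B_l$, solve $\ii n_l\cT h=-E_n$ with $h=0$ at $s=0$. Take $u=k^{-N-1}\chi h\,e^{\ii kn_l\phi_l}$, which vanishes on $\Sigma$. By \eqref{wkb}, the term left at order $N$ has coefficient
\[
(1-\chi)E_n+2\ii n_l\chi'h .
\]
It is compactly supported in $\cO\cap Q$, so this term belongs to $\cG$. \Fin

The next proposition is the main step. It says that if a wave can be driven by removable sources, then the $r$-th power of its amplitude is removable.

\begin{proposition}\label{prop:beam}
Let $\alpha$ be an amplitude on an anchored beam, and let $e\in\R^m$. Assume that $[c\,\cT\alpha]e\in\cG$ for every $c\in C^\infty(U)$. Then $[\alpha^r]F(e)\in\cG$.
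\end{proposition}

\Proof Fix $H\in\cS$ and $\lambda\in\R$, and set $G=\lambda[\alpha^r]F(e)$. We must show that $H+G\in\cS$. Choose $w\in\cW$ with $\cN(w)\equiv H$, and put $y=\bar y+w$.

\emph{Step 1: the averaged equation.} For a real $2\pi$-periodic trigonometric polynomial $\Phi$, set
\[
W(x,t,\sigma)=\bigl(\alpha_1(x,t)\Phi(\sigma_1)-\alpha_2(x,t)\Phi(\sigma_2)\bigr)e .
\]
Let $\langle\cdot\rangle$ denote the average in $\sigma$, and let $\mu_l=\langle\Phi^l\rangle$.

We can make $(\mu_1,\dots,\mu_r)$ arbitrarily close to $(0,\dots,0,\lambda)$. Indeed, since $r$ is odd, there is $\eta\in C_c^\infty(0,2\pi)$ with $\frac1{2\pi}\int\eta^r=\lambda$. The $l$-th moment of the periodized function $n^{1/r}\eta(n\sigma)$ is $\frac1{2\pi}n^{l/r-1}\int\eta^l$. We take $n$ large and approximate this function uniformly by trigonometric polynomials.

Expanding the polynomial $f$, we get, for $\mathsf y\in\R^m$,
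\begin{equation}\label{avg}
\Box\langle W\rangle+\langle f(\mathsf y+W)\rangle=f(\mathsf y)+G+\varepsilon(x,t,\mathsf y).
\end{equation}
Here $\varepsilon$ is a polynomial in $\mathsf y$ of degree at most $r-1$, with coefficients in $\cD$. These coefficients tend to zero in $C^{j_0}$ as the moments tend to $(0,\dots,0,\lambda)$. To see this, note that the term of degree $r$ in $W$ has average
\[
\mu_r(\alpha_1^r-\alpha_2^r)F(e)+\text{terms containing some } \mu_l \text{ with } 1\le l<r,
\]
and that every other contribution of $W$ contains such a $\mu_l$.

Apply Lemma~\ref{lem:inv} with $g=(f+\varepsilon)(y+z)-(f+\varepsilon)(y)$ and $E=-\varepsilon(y)$. For a suitable $\Phi$, which is now fixed, we obtain $w'\in\cW$ such that
\begin{equation}\label{eff}
\cN(w')+\varepsilon(y')\equiv H,\qquad y':=\bar y+w' .
\end{equation}

\emph{Step 2: an approximate solution of any order.} Let
\[
u^0=W(x,t,k\phi_1,k\phi_2)=[\alpha\,\Phi(k\phi)]e\in\cW .
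\]
By \eqref{wkb}, \eqref{avg} and \eqref{eff},
\begin{equation}\label{res0}
\cN(w'+u^0)-H-G\equiv\bigl[k\Phi'(k\phi)\,\cT\alpha\bigr]e+E^0,
\end{equation}
where $E^0$ is an oscillating sum of order $0$ with zero mean. The first term on the right is removable by hypothesis, because $\phi$ depends only on $\zeta$.

We claim that, for every $N\ge1$, there is $u=u^0+\mathrm{Osc}_1$ in $\cW$ such that
\begin{equation}\label{resN}
\cN(w'+u)=H+G+G_k+\mathrm{Osc}_N,\qquad G_k\in\cG .
\end{equation}
Adding a term $\mathrm{Osc}_{N+1}$ to $u$ changes $f(y'+u)$ by $\mathrm{Osc}_{N+1}$. The case $N=1$ therefore follows from \eqref{res0} and Lemma~\ref{lem:corr}.

Assume \eqref{resN}, and let $E_0$ be the mean of the term of order $N$. Set
\[
\bar V=\langle Df(y'+W)\rangle,\qquad z=-\Lambda_{\bar V}E_0\in\cW .
\]
Adding $k^{-N}z$ to $u$ changes $\cN(w'+u)$ by
\[
k^{-N}\bigl(\Box z+Df(y'+u^0)z\bigr)+\mathrm{Osc}_{N+1}.
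\]
The new mean at order $N$ is $E_0+\Box z+\bar Vz\equiv0$, and we include it in $G_k$. Lemma~\ref{lem:corr} removes the other terms of order $N$. This proves the claim for $N+1$.

\emph{Step 3: an exact solution.} Take $N>j_0(A+1)$, with $A$ as in Lemma~\ref{lem:inv}. The coefficients of
\[
g(x,t,z)=f(y'+u+z)-f(y'+u)
\]
are bounded in $L^\infty$ independently of $k$, and by $K=Ck^{j_0}$ in $C^{j_0}$. The last term of \eqref{resN} is $O(k^{j_0-N})=o(K^{-A})$ in $H^{j_0}$. For large $k$, Lemma~\ref{lem:inv} gives $z\in\cW$ with
\[
\cN(w'+u+z)\equiv H+G+G_k .
\]
Thus $H+G+G_k\in\cS$. Since $G_k$ is removable, $H+G\in\cS$. \Fin

No bound on $G_k$ was needed in this proof. This is what allows us to iterate.

\subsection{Growth of the set $\cO$ and proof of Theorem~\ref{th:main}}

\begin{lemma}\label{lem:leg}
For every anchored beam, $B_1\subset\cO$.
\end{lemma}

\Proof Let $\theta(s,\zeta)=\int_0^sa^{r-1}\,ds'$. We first show, by induction on $n\ge0$, that
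\begin{equation}\label{ind}
[\chi\,c\,a^r\theta^n]\,e\in\cG\qquad\forall c\in C_c^\infty(U),\ \forall e\in\R^m .
\end{equation}
Choose $c_0\in C_c^\infty(U)$ equal to $1$ on the support of $c$. For $\delta\in\R$, consider the amplitude
\[
\alpha=\chi\,a\,(c_0+\delta c\,\theta^n).
\]
Up to a function supported in $|s|\ge\ell/2$, we have $\cT\alpha=2\delta n\,\chi c\,a^r\theta^{n-1}$, which is read as zero if $n=0$. By the induction hypothesis, Proposition~\ref{prop:beam} applies. Hence $[\alpha^r]F(e)\in\cG$ for all $\delta$ and $e$.

This expression is a polynomial in $\delta$, so its linear coefficient $r[\chi^rc\,a^r\theta^n]F(e)$ lies in $\cG$. We may replace $\chi^r$ by $\chi$, since the beam is anchored. The vectors $F(e)$ span $\R^m$, and \eqref{ind} follows.

Now let $h\in C_c^\infty(B_1\cap Q)$ be scalar. We view it as a function of $(s,\zeta)$ that vanishes on the second leg, so that $h=[h]$. Since $\partial_s\theta>0$, the quotient $h/a^r$ is a smooth compactly supported function of $(\theta,\zeta)$. Approximate it in $C^{j_0}$ on compact sets by polynomials in $(\theta,\zeta)$, and multiply by a cutoff in $\zeta$. Then \eqref{ind} and Lemma~\ref{lem:G} give $[\chi h]e\in\cG$. Also $[(1-\chi)h]e\in\cG$, so $he\in\cG$. \Fin

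\begin{proposition}\label{prop:hull}
We have $D\subset\cO$.
\end{proposition}

\Proof Fix $t_0\in[\varrho_0,T-\varrho_0]$ and $c>0$, and let $\psi$ be given by \eqref{psi}. Suppose that the compact set $\{\psi\ge c\}\setminus\cO$ in $\overline Q$ is not empty. Let $(x,t)$ maximize $\psi$ on it. Every point of $\overline Q$ where $\psi$ is larger then belongs to $\cO$.

Put $X=x-x_0$ and $\varpi=\beta(t-t_0)$. Since $\psi(x,t)>0$, we have $|\varpi|<|X|$. For a unit vector $\xi$,
\begin{equation}\label{convex}
\psi(x+s\xi,t+s)=\psi(x,t)+2s(X\cdot\xi-\varpi)+(1-\beta)s^2 .
\end{equation}

If $x\in\Omega$, choose $\xi$ with $X\cdot\xi=\varpi$, which is possible because $d\ge2$.

If $x\in\partial\Omega$, then $x\notin\Gamma_0$. Hence $X=X_\top+X_\nu\nu$ with $X_\top$ tangential and $X_\nu<0$. Take
\[
\xi=\xi_\top+\xi_\nu\nu,\qquad \xi_\top=\frac{\varpi X_\top}{|X|^2},\qquad \xi_\nu=\sqrt{1-|\xi_\top|^2}.
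\]
The inequality $|\varpi|<|X|$ gives $\xi_\nu>|\varpi X_\nu|/|X|^2$. With $\xi'=\xi_\top-\xi_\nu\nu$, it follows that
\[
X\cdot\xi-\varpi=-\frac{\varpi X_\nu^2}{|X|^2}+\xi_\nu X_\nu<0,\qquad
X\cdot\xi'-\varpi=-\frac{\varpi X_\nu^2}{|X|^2}-\xi_\nu X_\nu>0 .
\]

In both cases, \eqref{convex} shows that $\psi>\psi(x,t)$ for small $s\ne0$ along the straight or reflected ray through $(x,t)$. Choose $\ell$ small and then $U$ small. We obtain an anchored beam with $(x,t)\in B_1$, and Lemma~\ref{lem:leg} gives a contradiction. Hence $\{\psi>0\}\subset\cO$.

If $x_0\in\Omega$, every light ray through $(x_0,t_0)$ lies in $\{\psi>0\}$ away from that point. So $(x_0,t_0)\in\cO$ as well, again by Lemma~\ref{lem:leg}.

Finally, let $(x,t)\in D$. If $x\ne x_0$, then $|t-t_0|<|x-x_0|$ for some $t_0\in[\varrho_0,T-\varrho_0]$, and so $\psi(x,t)>0$. If $x=x_0$, we take $t_0=t$. \Fin

\noindent\textsc{Proof of Theorem~\ref{th:main}:} By Proposition~\ref{prop:hull}, $C_c^\infty(D\cap Q)\subset\cG$. It remains to deal with the boundary values of $H_0$.

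Let $\rho$ be the distance to $\partial\Omega$. Since $\Sigma$ is noncharacteristic, the equation $\cN(w)=-H_0$ has a unique formal solution $\sum_{l\ge2}w_l\rho^l$, with smooth coefficients $w_l$ on $\Sigma$. These coefficients are supported in $\Sigma\cap\operatorname{supp}H_0$. By Borel's lemma, there is $w\in\cW$, supported in $D$, with this Taylor series.

The function $H_1=H_0+\cN(w)$ is supported in $D$ and vanishes to infinite order on $\Sigma$. It is therefore a limit in $H^{j_0}$ of elements of $C_c^\infty(D\cap Q)$, and so $H_1\in\cG$. Since $\cN(w)\in\cS$, we conclude that $-H_0=\cN(w)-H_1\in\cS$. \Fin

\section{Two applications}\label{sec:app}

\subsection{Boundary control of a ball}

Let $B=\{|x|<R_0\}$ and $K_\varrho=\{t\ge0,\ t+|x|\le\varrho\}$. Boundary controls on $\partial B$ have no influence in the cone $K_{R_0}$. This turns out to be the only constraint.

\begin{corollary}\label{cor:ball}
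Assume \eqref{hypf}. Let $T>2R_0$, and let $(y_0,y_1)$ and $(z_0,z_1)$ be smooth on $\overline B$. The following statements are equivalent.
\begin{enumerate}
\item[(i)] The equation $\Box y+f(y)=0$ has a smooth solution on $\overline B\times[0,T]$ with Cauchy data $(y_0,y_1)$ at $t=0$ and $(z_0,z_1)$ at $t=T$.
\item[(ii)] The Cauchy problems with data $(y_0,y_1)$ and $(z_0,-z_1)$ both have smooth solutions on $K_{R_0}$.
\end{enumerate}
\end{corollary}

\Proof Restriction and time reversal show that (i) implies (ii).

Assume (ii). Extend either solution to a function $\tilde y\in C_c^\infty(\R^{d+1})$. The residual $E=\Box\tilde y+f(\tilde y)$ vanishes to infinite order on $K_{R_0}$. Multiply it by a cutoff at scale $\delta$ that equals $1$ on $K_{R_0+\delta}$ and is supported within distance $C\delta$ of $K_{R_0}$. The resulting function $E_\delta$ tends to zero in every Sobolev space as $\delta\to0$.

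For small $\delta$, the energy method gives a smooth solution on $\R^d\times[0,R_0+1]$ of
\[
\Box u+f(\tilde y+u)-f(\tilde y)=-E_\delta,\qquad (u,u_t)(\cdot,0)=0 .
\]
Then $\tilde y+u$ solves the equation on $K_{R_0+\delta}$, with the prescribed data on $\overline B$.

Choose $R_0<R<\varrho<\min(R_0+\delta,T/2)$. Let $\Omega=\{|x|<R\}$, $\omega=\{R_0<|x|<R\}$ and $x_0=0$. Multiply both extended solutions by a function of $x$ that equals $1$ near $\overline B$ and vanishes near $\partial\Omega$. Reverse time in the second one and apply Theorem~\ref{th:main}. The restriction of the resulting $y$ to $\overline B\times[0,T]$ satisfies (i). \Fin

The threshold $2R_0$ is optimal, since for $T<2R_0$ the forward and backward cones overlap.

\subsection{The energy-critical equation}

We now prove Theorem~\ref{th:crit}. The data are rough, so we replace $\cS$ and $\cG$ by low-regularity versions. Set
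\[
X=L^5(0,T;L^{10}(\Omega)),\quad Y=L^1(0,T;L^2(\Omega)),\quad Z=L^{5/4}(0,T;L^{5/2}(\Omega)).
\]
We use two results of Burq, Lebeau and Planchon \cite{BLP}; see also \cite{BSS}. First, the Dirichlet problem satisfies the Strichartz estimate
\[
\|z\|_X\le C\bigl(\|(z,z_t)(0)\|_{H^1_0\times L^2}+\|\Box z\|_Y\bigr).
\]
Second, the equation $\Box y+y^5=0$ has a finite-energy solution in $X$ for all data in $H_0^1\times L^2$. Since $\|Vz\|_Y\le\|V\|_Z\|z\|_X$, the linear Cauchy problem for $\Box+V$ is also well posed when $V\in Z$.

Let $y^-$ be the free solution with data $(y_0,y_1)$ at $t=0$, and $y^+$ the one with data $(z_0,z_1)$ at $t=T$. Define $\bar y$ by \eqref{ybar}. Then $H_0=\Box\bar y+\bar y^5$ belongs to $Y$ and is supported in $D$.

Let $\cE$ be the space of finite-energy functions with $\Box z\in Y$ and zero Cauchy data at $t=0$ and $t=T$, normed by $\|\Box z\|_Y$. It embeds continuously in $X$ and compactly in $L^2(Q)$.

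We call $V\in Z$ \emph{good} if there is a bounded linear map $\Lambda:Y\to\cE$ such that $(\Box+V)\Lambda H\equiv H$ for all $H\in Y$. Suppose that $V$ is good and $V'\in Z$, and let $S=(V'-V)\Lambda$, an operator on $Y$. Then
\begin{equation}\label{pert}
\|S^2\|\le\tfrac12\quad\Longrightarrow\quad V'\text{ is good, with }\ \Lambda'=\Lambda(1-S)(1-S^2)^{-1}.
\end{equation}
The contraction argument of Lemma~\ref{lem:inv} now takes the following form.

\begin{lemma}\label{lem:inv2}
For every $M$ there is $c(M)>0$ with the following property. Let $g=Vz+\sum_{l=2}^5c_lz^l$, where $V$ is good with $\|\Lambda\|\le M$. Assume that each $c_l$ has norm at most $M$ in $L^{5/(5-l)}(0,T;L^{10/(5-l)})$. If $\|E\|_Y\le c(M)$, there is $z\in\cE$ such that $\Box z+g(z)\equiv E$ and $\partial_zg(z)$ is good.
\end{lemma}

\Proof By H\"older's inequality, $z\mapsto\Lambda(E-\sum c_lz^l)$ is a contraction on a small ball of $X$. At its fixed point, $\partial_zg(z)-V$ is small in $Z$, so \eqref{pert} applies. \Fin

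\begin{lemma}\label{lem:good}
The potential $V=5\bar y^4$ is good.
\end{lemma}

\Proof Given $H\in Y$ and a potential in $Z$, solve the linear equation forward from zero data at $t=0$, and backward from zero data at $t=T$. Glue the two solutions by a time cutoff that varies only in $(\varrho,T-\varrho)$. This gives an element of $\cE$ that solves the equation up to an $L^2$ error supported in the slab $\Omega\times(\varrho,T-\varrho)$. For the zero potential, Proposition~\ref{prop:lin} removes this error. So $0$ is good; let $\Lambda^0$ be a corresponding operator.

Bounded functions are dense in $Z$, so $V\Lambda^0$ is compact on $Y$. Hence $1+V\Lambda^0$ is Fredholm of index zero. The space
\[
\mathcal R=\{H\in Y:\ H\equiv(\Box+V)w\text{ for some }w\in\cE\}
\]
contains its range, and is therefore closed.

Let $q\in L^\infty(0,T;L^2(\Omega))$ annihilate $\mathcal R$. Then $q=0$ in $\omega_T$. Also $\Box q=0$ in $Q\setminus(C_-^\varrho\cup C_+^\varrho)$, because $V$ vanishes there.

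Take $(x,t)$ in the slab with $x\ne x_0$, and put $e=(x-x_0)/|x-x_0|$. The half-line $x+se$, $s\ge0$, first leaves $\Omega$ at a point of $\Gamma_0$. It therefore reaches a point $x+\ell e\in\omega$ while still in $\Omega$. The triangle
\[
\{(x+se,t'):\ 0\le s\le\ell,\ |t'-t|\le s\}
\]
lies in $Q\setminus(C_-^\varrho\cup C_+^\varrho)$, and $q$ vanishes near its side $s=\ell$.

We use Holmgren's theorem in the form \cite[Theorem 8.6.8]{Hor}. A solution of a constant-coefficient equation in an open convex set vanishes if it vanishes in an open convex subset that meets every characteristic hyperplane meeting the larger set. Every characteristic hyperplane that meets the triangle meets its side $s=\ell$. The same holds for their $\delta$-neighbourhoods, so $q=0$ near $(x,t)$.

Thus $q$ vanishes in the slab. By the gluing above, every $H\in Y$ differs from an element of $\mathcal R$ by a function supported in the slab. Hence $q=0$ and $\mathcal R=Y$.

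Finally, choose finitely many $w_l\in\cE$ such that the functions $(\Box+V)w_l$, modified by elements of $L^2(\omega_T)$, span a complement of the range of $1+V\Lambda^0$. Add to $\Lambda^0$ a finite-rank operator that maps a basis of the kernel onto the $w_l$. Composing the sum with $\Box+V$ gives, up to $\equiv$, an isomorphism of $Y$. Composing the sum with the inverse of this isomorphism gives the required $\Lambda$. \Fin

\noindent\textsc{Proof of Theorem~\ref{th:crit}:} Define
\[
\begin{aligned}
\cS'&=\{H\in Y:\ \cN(w)\equiv H\text{ for some }w\in\cE\text{ such that }5(\bar y+w)^4\text{ is good}\},\\
\cG'&=\{G\in Y:\ \cS'+\R G\subset\cS'\}.
\end{aligned}
\]
By Lemma~\ref{lem:good}, $0\in\cS'$. By Lemma~\ref{lem:inv2}, $\cS'$ is open in $Y$. As in Lemma~\ref{lem:G}, $\cG'$ is then a closed subspace of $Y$ containing $L^2(\omega_T)$.

From here on, $\cG$ stands for $\cG'\cap\cD$, and $\cO$ is defined from this space. Lemmas~\ref{lem:G} and~\ref{lem:corr} remain valid. We claim that Proposition~\ref{prop:beam} does too.

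Let $H\in\cS'$. We repeat Step 1 of its proof, using \eqref{pert} and Lemma~\ref{lem:inv2}. This gives $\Phi$ and $w'\in\cE$ satisfying \eqref{eff}, and
\[
\bar V=\langle5(y'+W)^4\rangle
\]
is good. Let $\Lambda$ be a corresponding operator.

Formula \eqref{res0} still holds, but the finitely many coefficients of $E^0$ now lie in $Y$. Given $\delta>0$, approximate them in $Y$ by smooth functions compactly supported in the same legs, and apply Lemma~\ref{lem:corr}. We obtain $u=u^0+\mathrm{Osc}_1$ such that
\begin{equation}\label{rescrit}
\cN(w'+u)\equiv H+G+G_k+E_k,\qquad G_k\in\cG',\qquad \limsup_{k\to\infty}\|E_k\|_Y\le\delta .
\end{equation}

Put $V_k=5(y'+u)^4$ and $S_k=(V_k-\bar V)\Lambda$. For large $k$, the norms $\|y'+u\|_X$ and $\|S_k\|$ are bounded independently of $\delta$. We show that $\|S_k^2\|\to0$.

Up to $o(1)$ in $Z$, the difference $V_k-\bar V$ is a finite sum of terms $b_ne^{\ii k(n_1\phi_1+n_2\phi_2)}$, with $n\ne0$ and $b_n\in Z$. By density, we may assume that the $b_n$ are smooth and compactly supported in the relevant legs. The phases have no critical points there. So this sum, denoted by $\Theta_k$, is bounded in $L^\infty$ and tends weakly to zero.

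For each $z\in L^2(Q)$, we have $\Theta_kz\rightharpoonup0$. Since $\Lambda:Y\to L^2(Q)$ is compact, $\Lambda\Theta_kz\to0$ in $L^2(Q)$, uniformly for $z$ in compact sets. Using the compactness of $\Lambda$ again, we get $\|\Lambda\Theta_k\Lambda\|_{Y\to L^2}\to0$. Multiplying by $\Theta_k$ gives $\|S_k^2\|\to0$.

By \eqref{pert}, $V_k$ is good for large $k$. Moreover, Lemma~\ref{lem:inv2} applies to $g=f(y'+u+z)-f(y'+u)$ with a constant $M$ independent of $\delta$. Choose $\delta<c(M)$, and then $k$ large. We can then remove $E_k$ from \eqref{rescrit}, so $H+G+G_k\in\cS'$ and $H+G\in\cS'$. This proves the claim.

Lemma~\ref{lem:leg} and Proposition~\ref{prop:hull} use only Lemma~\ref{lem:G} and Proposition~\ref{prop:beam}. Hence $C_c^\infty(D\cap Q)\subset\cG'$, and by density $H_0\in\cG'$. Since $0\in\cS'$, we get $-H_0\in\cS'$. If $w\in\cE$ is the corresponding function, then $y=\bar y+w$ has the prescribed Cauchy data and satisfies $\Box y+y^5\equiv0$. \Fin

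\section{Further comments and concluding remarks}\label{sec:com}

\begin{enumerate}
\item In \cite{CFM}, the variational formulation is used to construct convergent finite element approximations. Here we use two other features of \eqref{var}. Its coercivity is insensitive to oscillations of the potential, and its optimality system can be differentiated in time. Together they give \eqref{tame}, whose loss is only polynomial in the frequency. An expansion of finite order is enough to compensate for such a loss.

\item Theorem~\ref{th:main} uses no conserved energy, no sign condition and no Strichartz estimate. It applies to systems without a variational structure. It says nothing about global regularity for supercritical equations, nor about rough supercritical data.

\item The degree must be odd in our argument, so that the mean source can have either sign. The multiplier condition is used for Lemma~\ref{lem:obs}, for Lemma~\ref{lem:good}, and to work with short beams free of caustics. We do not treat even degrees or the general geometric control condition.

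\item The proofs give no useful bound on the size of the control, since each use of Proposition~\ref{prop:beam} introduces a new and much higher frequency.
\end{enumerate}

\appendix
\section{Appendix: On the proof of Lemma~\ref{lem:obs}}

We use a compactness-uniqueness argument, as in \cite{BLR}. Let $\omega'=\Omega\cap O'$. Since $T-4\tau>2R$, the internal observability theorem of \cite[Chapter VII]{Lions} gives
\begin{equation}\label{lions}
\sup_{t\in J}\|(q,q_t)(t)\|_{L^2\times H^{-1}}\le C\|q\|_{L^2(\omega'\times(2\tau,T-2\tau))}
\end{equation}
for every weak solution of $\Box q=0$.

Suppose that \eqref{obs} fails. Then there are $V_n$ and $q_n$ such that
\[
\|V_n\|_{L^\infty}\le M,\qquad\|q_n\|=1,\qquad\|\Box q_n+V_n^{\mathsf T}q_n\|+\|\kappa q_n\|\to0 .
\]
Write $q_n=q_n^0+q_n^1$, where $\Box q_n^0=0$ and $q_n^1$ has zero data at $t=0$. The $q_n^1$ are bounded in the energy space, so a subsequence converges in $L^2(\Omega\times J)$. Then $\kappa q_n^0$ converges, and by \eqref{lions} so does $q_n^0$. Passing also to a weak-$*$ limit $V$ of $V_n$, we obtain $q=q^0+q^1$ with
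\[
\|q\|=1,\qquad \Box q+V^{\mathsf T}q=0,\qquad \kappa q=0 .
\]

The function $q^1$ has finite energy, and $q^0=-q^1$ where $\kappa=1$. Applying \eqref{lions} to time difference quotients of $q^0$ shows that $q^0$ has finite energy. Hence so does $q$.

Fix $t_0\in[\varrho_0,T-\varrho_0]$ and $c>0$. Let $u=\eta(\psi)q$, where $\eta$ is smooth, vanishes on $(-\infty,c]$ and equals $1$ on $[2c,\infty)$. The function $u$ is supported in $2\tau<t<T-2\tau$ and vanishes near $\Gamma_0$. Moreover,
\[
|\Box u|\le CM|u|+C\bigl(|q|+|\nabla_{x,t}q|\bigr)1_{\{c\le\psi\le2c\}} .
\]

If $x_0\notin\overline\Omega$, we apply Theorem~\ref{th:carl} in $\Omega$. If $x_0\in\Omega$, we apply it in $\Omega$ minus a small closed ball centred at $x_0$. This is allowed because $u$ vanishes near that ball. In both cases the boundary term is zero. For large $s$, the term $CM|u|$ is absorbed, and
\[
s^3\iint e^{2s\varphi}|u|^2\le C\exp\bigl(2s\,e^{\lambda(2c+C_0)}\bigr).
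\]
Letting $s\to\infty$, we find that $q=0$ where $\psi>2c$.

Since $c$ and $t_0$ are arbitrary, $q$ vanishes almost everywhere in $\Omega\times(\varrho_0,T-\varrho_0)$. Uniqueness for the Cauchy problem gives $q=0$, which contradicts $\|q\|=1$. \Fin

\end{document}
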